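\documentclass[10pt, a4paper]{amsart}
\usepackage[hmargin=20mm, vmargin=20mm, includefoot, twoside]{geometry}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{step}{Step}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\wX}{\widetilde{X}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\begin{document}

\title{Cycle-free groups and semigroups have solvable word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Word problem, Adian presentation, tower, locally indicable group}
\subjclass[2020]{20F10, 20M05, 20F65}
\begin{abstract}
We give an algorithm which solves the word problem in every group, and hence in every semigroup, defined by a finite presentation that is cycle-free in the sense of Adian.
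\end{abstract}

\maketitle

\section{Introduction}

In 1932, Magnus solved the word problem for groups with one defining relation \cite{M}. Working on the same problem for semigroups, Adian singled out a class of presentations, with any number of relations, for which the semigroup embeds in the group with the same presentation \cite{A}. Remmers later proved this embedding theorem geometrically \cite{R}.

\begin{defn}
Consider a presentation $\langle \mathcal{A}\mid u_1=v_1,\dots,u_q=v_q\rangle$ in which all $u_i,v_i$ are nonempty positive words. Its \emph{left graph} has vertex set $\mathcal{A}$ and, for each $i$, an edge joining the first letters of $u_i$ and $v_i$. The \emph{right graph} is defined in the same way from the last letters. The presentation is \emph{cycle-free} if both graphs are forests; in particular, they have no loops or multiple edges.
\end{defn}

Our result is the following.

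\begin{thm}\label{main}
There is an algorithm which, given a finite cycle-free presentation and a word $w$ in the generators and their inverses, decides whether $w$ represents the identity of the group so presented. Consequently, the word problem is also solvable in every semigroup with a finite cycle-free presentation.
\end{thm}

The second assertion follows from the first by Adian's embedding theorem. For one relation, Theorem~\ref{main} is due to Magnus and Adian. Sarkisian published a solution of the general case in 1981 \cite{S}, but her argument was later found to have a gap; see \cite{N}. To our knowledge the problem has remained open, for groups and for semigroups, outside special classes such as those of \cite{I}.

The geometric part of our proof has a parallel in Zadnik's proof that finitely presented subgroups of systolic groups are systolic \cite{Z}; see also \cite{HP}. There one keeps the vertex set fixed, adds the edges which the ambient complex provides until no more can be added, and reads off the desired property from maximality. We borrow the device of adding edges in Step~\ref{leaves}, and Step~\ref{fill} has a similar stabilization argument on the vertices of a loop, with directed paths in place of edges. The other borrowed ideas are credited where they are used.

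\subsection{Notation and outline}

A \emph{directed complex} is a $2$-complex with oriented edges in which each $2$-cell is attached along $uv^{-1}$, where $u$ and $v$ are nonempty directed paths. These paths are the \emph{sides} of the cell, and they run from its \emph{source} to its \emph{sink}. The \emph{out-link} of a vertex $x$ has a vertex for each edge leaving $x$, and for each $2$-cell with source $x$ an edge joining the first edges of its sides. The \emph{in-link} is defined symmetrically. The complex is \emph{cycle-free} if all out-links and in-links are forests. Maps are combinatorial and preserve orientations, and an \emph{immersion} is a locally injective map. The \emph{support} of a chain is the union of the closed cells with nonzero coefficient.

Fix a finite cycle-free presentation of a group $G$. Its presentation complex $X$ is cycle-free, and so is every complex immersed in $X$. We identify the vertex set of the universal cover $\wX$ with $G$. A path $p$ in a complex $Y$ mapping to $X$ has a \emph{label} $[p]\in G$. Given a ring $E$ and a homomorphism $G\to E^\times$, let $C_i(Y;E)$ be the free left $E$-module on the $i$-cells of $Y$. For a $2$-cell $\sigma$ with sides $e_1\cdots e_a$ and $e'_1\cdots e'_b$, put
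\begin{equation}\label{bd}
\partial\sigma=\sum_{i=1}^a[e_1\cdots e_{i-1}]\,e_i-\sum_{i=1}^b[e'_1\cdots e'_{i-1}]\,e'_i. \tag{$\diamondsuit$}
\end{equation}
Vectors are rows, and matrices act on the right.

The plan is as follows. We first show that $\partial$ is injective over a division ring containing $\Z G$. Next, we fill a loop of length $n$ in $\wX$ by a complex $\Delta$ with $H_1(\Delta)=0$, built in at most $n^2+2$ rounds. It then suffices to bound the size of $\Delta$. To do so, we lift $\Delta$ through a tower of abelian covers, as in \cite{H}. Linear algebra bounds the size of each floor of the tower. A well-ordering argument shows that the tower cannot be infinite. This argument works in every model of a certain first-order theory, so a bound on the height can be found by searching for a proof in that theory.

\section{Proof of the theorem}

We begin with two known properties, compare \cite{R} and \cite{W1}, and include their short proofs. Recall that a group is \emph{locally indicable} if each of its nontrivial finitely generated subgroups maps onto $\Z$.

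\begin{fact}\label{basic}
In a cycle-free complex, no nonempty closed directed path is null-homotopic. The group $G$ is locally indicable.
\end{fact}

\begin{proof}
Suppose that such a path bounds a reduced disc diagram with $n_0$ vertices, $n_1$ edges and $n_2$ faces. Every vertex has both an incoming and an outgoing edge. This is clear on the boundary, and at an interior vertex the contrary would give an immersed closed path in a forest. So each vertex has at least two corners between an incoming and an outgoing edge, if we count the corners of the outer region too. Each face has two corners not of this kind. There are $2n_1$ corners in total, so $n_0-n_1+n_2\leq0$. This is impossible, since the diagram is contractible.

By \cite[Theorem~3.3]{W2}, local indicability follows if every finite connected complex $Y$ immersed in $X$ is contractible or has $\chi(Y)\leq0$. We check this by induction on the number of cells. We have $\chi(Y)=\sum_x(1-o(x))$, where $o(x)$ is the number of components of the out-link of $x$. Thus if $\chi(Y)>0$, some vertex has no outgoing edge. Unless $Y$ is a point, the in-link of this vertex has a vertex of valence at most one, which is an edge $e$ occurring at most once in the boundaries of $2$-cells. If $e$ occurs once, collapse it and apply induction. Otherwise apply induction to the components of $Y-e$. Since $\chi(Y)>0$, there are two of them and both are contractible.
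\end{proof}

For each $2$-cell of $X$ choose an increasing homeomorphism between its sides, and join corresponding interior points of the sides by disjoint arcs in the cell. Lift these arcs to $\wX$. They are the edges of a locally finite graph whose vertices are the points of the one-skeleton. A component of this graph that contains no vertex of $\wX$ is a \emph{leaf}. Only countably many points of the one-skeleton lie on no leaf. Hence every edge meets a leaf, and every $2$-cell contains an arc of a leaf.

\begin{step}\label{leaves}
Every leaf $\ell$ is a tree and meets each directed path at most once. There is a function $h_\ell:G\to\{0,1\}$ which increases along the edges meeting $\ell$ and is constant along the other edges. For any leaves $\ell,\ell'$, the map $(h_\ell,h_{\ell'}):G\to\{0,1\}^2$ is not onto.
\end{step}

\begin{proof}
If the first assertion fails, then $\ell$ contains an embedded cycle $\gamma$, or an embedded path $\gamma$ whose end precedes its start on a directed path. Subdivide the edges of $\wX$ at the points of $\gamma$. Then add the arcs of $\gamma$ one at a time as new edges, oriented along $\gamma$. Each arc cuts a $2$-cell into two cells with directed sides. It adds a vertex of valence one to an out-link and to an in-link. The result is a simply connected cycle-free complex with a closed directed path, contradicting Fact~\ref{basic}.

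The characteristic function of the set of edges meeting $\ell$ is a cocycle, so it is the coboundary of some $h_\ell:G\to\Z$. If an arc of $\ell$ lies in a cell $\sigma$, then $h_\ell$ has the same value at the source of $\sigma$ as at the initial vertices of the two edges joined by the arc. As $\ell$ is connected, we may normalize $h_\ell$ to vanish at the initial vertices of all edges meeting $\ell$. Its values are then $0$ and $1$.

Let $\ell'\ne\ell$, and extend $h_\ell$ to a locally constant function on the complement of $\ell$ in the one-skeleton. Arcs do not cross, so this extension has a constant value $b$ on $\ell'$. Likewise $h_{\ell'}$ has a constant value $b'$ on $\ell$. Following a path from a vertex $x$ until it first meets $\ell\cup\ell'$, we get $h_\ell(x)=b$ or $h_{\ell'}(x)=b'$.
\end{proof}

Let $\D$ be the division closure of $\Q G$ in the algebra of operators affiliated with the von Neumann algebra of $G$. For a subgroup $H$ of the multiplicative group of a division ring $E$, write $E_H$ for the division subring generated by $H$. Since $G$ is locally indicable, the following theorem of Jaikin-Zapirain and L\'opez-\'Alvarez applies.

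\begin{fact}[\cite{JL}]\label{atiyah}
The ring $\D$ is a division ring, and the rank over $\D$ of a matrix over $\Z G$ equals its von Neumann rank. Moreover, $\D$ is Hughes-free: if $H=N\rtimes\langle t\rangle\leq G$ is finitely generated and $\langle t\rangle\cong\Z$, then $\D_N$ and $t^{\pm1}$ generate a skew Laurent polynomial ring $\D_N[t^{\pm1}]$, whose Ore ring of fractions is $\D_H$.
\end{fact}

\begin{step}\label{inj}
For every finite complex $Y$ immersed in $X$, the map $\partial:C_2(Y;\D)\to C_1(Y;\D)$ is injective. In particular, $H_2(\wX)=0$.
\end{step}

We first order $G$ at random, using a variant of the formula of Dicks and \v{S}uni\'c for ordering a tree \cite{DS}. Then we apply an orthogonalization argument in the spirit of Linnell \cite{L}.

\begin{proof}
Let $\cH$ be the set of functions $h_\ell$. Each divides $G$ into two \emph{halves}, and is determined by this partition. For $x,y\in G$ let $\cH(x,y)=\{h\in\cH\mid h(x)\neq h(y)\}$, and give $h\in\cH(x,y)$ the \emph{sign} $h(y)-h(x)$. By Step~\ref{leaves}, inclusion of the halves containing $x$ totally orders $\cH(x,y)$. On a fixed edge path from $x$ to $y$, the first edge leaving the half of $x$ depends monotonically on $h$ and determines the sign of $h$. So $\cH(x,y)$ consists of finitely many maximal intervals of constant sign, which we call \emph{blocks}.

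Between two consecutive blocks there is a \emph{turn}. Associate to it the union $W$ of the halves containing $x$ of all earlier elements of $\cH(x,y)$, and the union $W'$ of the halves containing $y$ of all later ones. These two sets are disjoint and nonempty. As $x$ and $y$ vary we get countably many such sets, and $G$ permutes them. Assign to them independent uniform random numbers $\mu(W)\in[0,1]$. For $\cH(x,y)\neq\emptyset$ put
$$f(x,y)=\tfrac12(\text{sign of the first block}+\text{sign of the last block})+\sum_{\text{turns}}\operatorname{sgn}\big(\mu(W')-\mu(W)\big).$$
Almost surely, $f(x,y)$ is an odd integer and $f(y,x)=-f(x,y)$. We claim that
$$f(x,y)+f(y,z)+f(z,x)=\pm1$$
whenever the three terms are defined. Let $\cH_x=\cH(x,y)\cap\cH(x,z)$, and define $\cH_y,\cH_z$ likewise. Then $\cH(x,y)$ consists of $\cH_x$ followed by $\cH_y$, the latter with order and signs reversed. The contributions of the initial end of $\cH_x$ and of the turns inside $\cH_x$ cancel in the sum, and the same holds for $y$ and $z$. If $\cH_x\neq\emptyset$, let $\varepsilon_x$ be the sign of its last block and $W_x$ the union of its halves containing $x$. There are two cases.

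\textbf{Case (1).} The sets $\cH_x,\cH_y,\cH_z$ are nonempty. What remains of $f(x,y)$ is $\operatorname{sgn}(\mu(W_y)-\mu(W_x))$ if $\varepsilon_x=\varepsilon_y$, and zero otherwise. So either just one term survives, or we add the signs of the three cyclic differences of three distinct numbers. The sum is $\pm1$.

\textbf{Case (2).} Exactly one of them, say $\cH_y$, is empty. What remains is $\frac12(\varepsilon_x-\varepsilon_z)$, together with one turn if $\varepsilon_x=\varepsilon_z$. Again the sum is $\pm1$.

By the claim, the relation $f(x,y)>0$ totally orders the classes of vertices not separated by $\cH$. Order each class using further independent uniform numbers indexed by $G$. We obtain a random total order $\prec$ on $G$ whose law is invariant under left translations. For $a\in\mathcal{A}$ the set $\cH(x,xa)$ is a single positive block, so $x\prec xa$.

Let $Y$ have $m$ two-cells, listed in some order, and order the pairs $(g,\sigma)$ lexicographically, using $\prec$ on the first coordinate. Regard $g\,\partial\sigma$ as a vector in the Hilbert space with orthonormal basis $\{g'e\}$, where $g'\in G$ and $e$ is an edge of $Y$. Project onto the finitely many coordinates with $g'=g$. By (\ref{bd}), this kills $g''\partial\tau$ whenever $g''\succ g$. It sends $g\,\partial\tau$ to the difference of the first edges of the sides of $\tau$, and these differences are linearly independent because the out-links of $Y$ are forests. Hence $g\,\partial\sigma$ is not in the closed span of the later vectors. Let $\xi_{g,\sigma}$ be its normalized component orthogonal to this span.

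The $\xi_{g,\sigma}$ form an orthonormal family in the closed span $K$ of all the vectors $g\,\partial\sigma$. Write $P_K$ for the orthogonal projection onto $K$. Bessel's inequality and invariance of the law give
$$\dim_GK=\sum_e\langle P_Ke,e\rangle\geq\sum_{e,g,\sigma}\mathbb{E}\,|\langle\xi_{g,\sigma},e\rangle|^2=\sum_{e,g,\sigma}\mathbb{E}\,|\langle\xi_{1,\sigma},g^{-1}e\rangle|^2=m.$$
By Fact~\ref{atiyah}, the rank of $\partial$ over $\D$ is $m$. For the last assertion take $Y=X$.
\end{proof}

From now on, $w$ is a word of length $n\geq1$ and $k=n^2+2$. The next step is where we build the complex $\Delta$.

\begin{step}\label{fill}
Suppose that $w=1$ in $G$. There is a finite complex $\Delta$ with a map to $\wX$, and with connected subcomplexes $\Delta[0]\subseteq\dots\subseteq\Delta[k]=\Delta$, such that:
\begin{itemize}
\item[\textbf{(a)}] $\Delta[0]$ is the image of a closed path spelling $w$, and $H_1(\Delta)=0$;
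\item[\textbf{(b)}] $\Delta[j+1]$ is the union of $\Delta[j]$ and the supports of some integral $2$-chains with boundary in $\Delta[j]$, and each of these supports maps injectively to $\wX$;
\item[\textbf{(c)}] the number of cells of $\Delta$ is bounded by a computable function of the number of vertices in its image in $\wX$.
\end{itemize}
\end{step}

\begin{proof}
Every $1$-cycle in $\wX$ bounds a unique $2$-chain, its \emph{filling}. Each component of the support of the filling meets the cycle, since $H_2(\wX)=0$. Let $Z_0\subseteq\wX$ be the image of the closed path at $1$ spelling $w$, and let $V$ be its vertex set. Let $Z_{j+1}$ be the union of $Z_j$ and the supports of the fillings of all cycles in $Z_j$. It suffices to use a basis of cycles, so each $Z_j$ is finite and connected.

Every vertex of $Z_j$ outside $V$ has an outgoing edge in $Z_j$. Indeed, suppose that $x$ is a vertex of $Z_{j+1}-Z_j$ without one. Then $x$ lies in the support of a chain $c$ with $\partial c$ in $Z_j$. The corners of this support at $x$ form a nonempty subforest of the in-link. A vertex of valence one in this forest is an edge at $x$ with nonzero coefficient in $\partial c$, which is absurd. The same holds for incoming edges. By Fact~\ref{basic}, for each vertex $x$ of $Z_j$ we can therefore choose in $Z_j$ directed paths $\alpha_x$ from $V$ to $x$ and $\beta_x$ from $x$ to $V$, possibly trivial. For an edge $e$ from $x$ to $y$ we have the equality of chains
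$$\alpha_xe\beta_y-\alpha_y\beta_y=e+\alpha_x-\alpha_y.$$
Summing over a cycle, we see that every cycle in $Z_j$ is a linear combination of directed paths in $Z_j$ with ends in $V$.

Let $R_j\subseteq V\times V$ be the set of pairs joined by a directed path in $Z_j$. These sets increase, so $R_j=R_{j+1}$ for some $j\leq n^2$. Fix this $j$ and put $Z=Z_{j+1}$. Call a pair of directed paths with the same start and the same end a \emph{bigon}. Every directed path in $Z$ with ends in $V$ forms a bigon with a path in $Z_j$, and every cycle in $Z_j$ bounds in $Z$. Hence $H_1(Z)$ is generated by the cycles $p-p'$, where $(p,p')$ is a bigon in $Z$.

For such a bigon, let $c$ be the filling of $p-p'$, and let $S$ be the union of $p$, $p'$ and the support of $c$. We claim that $H_1(S)=0$. Any $2$-chain $d$ restricts to a finite $1$-chain $d|_\ell$ on a leaf $\ell$, each arc receiving the coefficient of its cell. The coefficient of $\partial(d|_\ell)$ at a point of an edge $e$ is the coefficient of $e$ in $\partial d$. By Step~\ref{leaves}, the tree $\ell$ meets either both of $p,p'$ once, or neither of them. Accordingly, $c|_\ell$ is the segment between the two intersection points, or zero. So $S\cap\ell$ is this segment, or is empty. If $d$ fills a cycle of $S$, then $d|_\ell$ has boundary in $S\cap\ell$, and is therefore supported in $S\cap\ell$. Every $2$-cell contains an arc of a leaf, so $d$ is supported in $S$. This proves the claim.

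Form $\Delta$ by gluing to $Z$, for each bigon $(p,p')$ in $Z$, a separate copy of $S$ along the connected graph $p\cup p'$. The Mayer--Vietoris sequence gives $H_1(\Delta)=0$. Put $\Delta[i]=Z_i$ for $i\leq j+1$, and $\Delta[i]=\Delta$ for $i\geq j+2$. Then (a) and (b) hold. Since directed paths in $\wX$ are embedded, the number of bigons is computably bounded in terms of the size of $Z$, which gives (c).
\end{proof}

We will use the following estimate twice. The lowest and highest degrees occurring in a nonzero vector $x$ of Laurent polynomials are denoted by $\ord x$ and $\deg x$.

\begin{fact}\label{degree}
Let $E[t^{\pm1}]$ be a skew Laurent polynomial ring over a division ring. Let $A$ be an $m\times m$ matrix over it, with all degrees in $[-L,L]$, such that $x\mapsto xA$ is injective. Then for $x\neq0$ we have
$$\ord x\geq\ord(xA)-2mL\quad\text{and}\quad\deg x\leq\deg(xA)+2mL.$$
\end{fact}

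\begin{proof}
Put $A'=At^L$ and $y=xA'$. Multiplying $x$ on the left by a power of $t$, we may assume that $\ord y=0$. Let $P_r$ be the left $E$-space of vectors with degrees in $[0,r)$. The matrix $A'$ embeds $P_r$ in $P_{r+2L}$ with codimension $2mL$. For large $r$, the vectors $y,ty,\dots,t^{2mL}y$ are thus dependent modulo $P_rA'$. So $py\in P_rA'$ for a nonzero polynomial $p$ of degree at most $2mL$. Injectivity gives $px\in P_r$, whence $\ord x\geq-2mL$. This implies the first inequality, and the second is symmetric.
\end{proof}

A \emph{marked complex} is a finite complex $Y$ immersed in $X$, with a basepoint and connected subcomplexes $Y[0]\subseteq\dots\subseteq Y[k]=Y$. We require that $Y[0]$ is the image of a closed path at the basepoint spelling $w$, and that $Y[j+1]$ is the union of $Y[j]$ and some closed $2$-cells. A \emph{quotient map} $Y\to Y'$ of marked complexes is a map over $X$ which preserves the basepoint and sends each $Y[j]$ onto $Y'[j]$. Up to isomorphism, there are finitely many marked complexes with a given number of vertices, and we can list them. If $\Delta$ is as in Step~\ref{fill} and $\Delta\to X$ factors as a surjection $\Delta\to Y$ followed by an immersion, then $Y$ is marked by the images of the $\Delta[j]$. We call such $Y$ an \emph{image of $\Delta$}.

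\begin{step}\label{floor}
From a marked complex $Y$ one can compute a number $b(Y)$ with the following property. If $Y$ is an image of $\Delta$, then there is an image $Y'$ of $\Delta$ with at most $b(Y)$ vertices, and a quotient map $Y'\to Y$ which is zero on $H_1(-;\Q)$.
\end{step}

\begin{proof}
Since $H_1(\Delta)=0$, the complex $\Delta$ lifts to the maximal free abelian cover of $Y$. Let $Y'$ be the image of the lift. Compute integral cocycles on $Y$ representing a basis of $H^1(Y;\Z)$. Each such cocycle $\varphi$ pulls back to the coboundary of a function $\lambda$ on the vertices of $\Delta$ vanishing at the basepoint. A vertex of $Y'$ is determined by its image in $Y$ and the values of these functions. So it suffices to bound each $\lambda$.

Let $m$ be the number of $2$-cells of $Y$. Let $L$ bound $|\varphi|$ on all edges, and on all initial segments of sides of $2$-cells. Take a central variable $t$, and let $\partial_t$ be the matrix over $\D[t^{\pm1}]$ obtained from (\ref{bd}) by replacing each label $[p]$ with $[p]t^{\varphi(p)}$. By Step~\ref{inj}, some $m$ columns of $\partial_t$ form a matrix $A$ which is invertible at $t=1$. Then $x\mapsto xA$ is injective: otherwise we could divide a kernel vector by the highest possible power of $t-1$ and set $t=1$.

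Let $c=\sum c_\sigma\sigma$ be one of the chains used to build $\Delta[j+1]$. For a cell $\sigma$ of $\Delta$, write $\bar\sigma$ for its image in $Y$, write $s_\sigma$ for its source, and let $g_\sigma\in G$ be the image of $s_\sigma$ in $\wX$. Put
$$x=\sum_\sigma c_\sigma\, g_\sigma\, t^{\lambda(s_\sigma)}\,\bar\sigma.$$
There is no cancellation in this sum, since the support of $c$ embeds in $\wX$. The vector $x\partial_t$ is obtained from $\partial c$ by the same formula, with initial vertices in place of sources. So all degrees in $xA$ are values of $\lambda$ on $\Delta[j]$. By Fact~\ref{degree}, the maximum of $|\lambda|$ grows by at most $(2m+1)L$ from $\Delta[j]$ to $\Delta[j+1]$. Therefore $|\lambda|\leq nL+k(2m+1)L$ on $\Delta$.
\end{proof}

A \emph{tower of height $r$} is a sequence $Y_0\leftarrow\dots\leftarrow Y_r$ of quotient maps of marked complexes, each zero on $H_1(-;\Q)$, such that $Y_0\subseteq X$ and $Y_{i+1}$ has at most $b(Y_i)$ vertices. There are finitely many towers of each height, and we can list them. Infinite towers are defined in the same way.

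To bound the height, we need some facts on orders; see \cite[Chapter~3]{DNR}. A right-invariant total order on a group is \emph{Conradian} if $g^2h>g$ for all $g,h>1$. Every locally indicable group has such an order. Restrictions to subgroups and reverses of Conradian orders are Conradian. A nontrivial finitely generated group with a Conradian order has a nonzero nondecreasing homomorphism to $\R$. A \emph{convex jump} is a pair of convex subgroups $C'\lneq C$ with no convex subgroup strictly between them; in a Conradian order, $C'$ is then normal in $C$. We state the following theorem of Gr\"ater with left and right interchanged.

\begin{fact}[\cite{G}]\label{grater}
Let $Q$ be a group with a Conradian order, and let $E$ be a division ring containing $\Q Q$ and generated by it. Suppose that for every convex jump $C'\lneq C$, elements of $C$ from distinct cosets of $C'$ are left linearly independent over $E_{C'}$. Then, for any Conradian order on $Q$, the right action of $\Q Q$ on the space of formal series $\sum_{g\in Q}a_gg$ with rational coefficients and well-ordered support extends to an action of $E$.
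\end{fact}

Let $T$ be the first-order theory of a division ring $E$ of characteristic zero, equipped with a subgroup $\Gamma\leq E^\times$, a Conradian order on $\Gamma$, and constants in $\Gamma$ indexed by $\mathcal{A}$ and satisfying the relations of $G$. We include in $T$ the following axiom scheme, suggested by the approximation theorem of \cite{JL}.
\begin{itemize}
\item[($\heartsuit$)] Let $A$ and $B$ be $m\times m$ matrices whose entries are integral linear combinations of $h_1,\dots,h_a\in\Gamma$ and of $g_1,\dots,g_b\in\Gamma$, respectively. Suppose that $g_j>1$ and $g_j>h_i^{\pm(2m+1)}$ for all $i,j$. If $A$ is invertible, then so is $A+B$.
\end{itemize}
There is one axiom for each choice of $m,a,b$ and of the integer coefficients. Thus the axioms of $T$ can be listed effectively from the presentation. In a model of $T$, let $Q\leq\Gamma$ be the subgroup generated by the constants. It is a quotient of $G$.

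\begin{step}\label{models}
The ring $\D$, with $\Gamma=G$ and any Conradian order, is a model of $T$. In every model of $T$, the group $Q$ and the ring $E_Q$ satisfy the hypotheses of Fact~\ref{grater}.
\end{step}

\begin{proof}
We verify ($\heartsuit$) in $\D$ by induction on $b$, the case $b=0$ being trivial. Let $H$ be generated by all the $h_i$ and $g_j$, and let $\varphi:H\to\R$ be a nonzero nondecreasing homomorphism. Then $\varphi(g_j)\geq(2m+1)|\varphi(h_i)|$. If some $\varphi(g_j)$ vanishes, then all $\varphi(h_i)$ vanish, so not all $\varphi(g_j)$ do. In that case move the terms with $\varphi(g_j)=0$ from $B$ to $A$, which stays invertible by induction. Thus, after renaming, we may assume that
$$\min_j\varphi(g_j)>2m\max_i|\varphi(h_i)|.$$
We now forget the order. The inequality is strict, so we may perturb and rescale $\varphi$ to make it a surjection onto $\Z$. Let $N$ be its kernel. If $A+B$ were singular, then by Fact~\ref{atiyah} we could clear denominators and find a nonzero vector $x$ over $\D_N[t^{\pm1}]$ with $xA=-xB$. But $\ord(xB)\geq\ord x+\min_j\varphi(g_j)$, which contradicts Fact~\ref{degree}.

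Now take any model of $T$, and suppose that independence fails for a convex jump $C'\lneq C$ of $Q$. Multiply a nontrivial relation on the right by the inverse of its least group element, and on the left by the inverse of the coefficient of that element. We get $1+\sum_jd_jg_j=0$, where $d_j\in E_{C'}$ and each $g_j$ exceeds all elements of $C'$. In a division ring, every element of the division closure of a subring is an entry of the inverse of a matrix over that subring \cite[Chapter~7]{C}. Taking a block sum of such matrices, we find an invertible matrix $A$ over the image of $\Z C'$, an integer row $u\neq0$, and integer columns $v_j$, such that $d_j=uA^{-1}v_j$. For $B=\sum_jv_jg_ju$ we have $uA^{-1}(A+B)=0$, contradicting ($\heartsuit$).

Finally, a nonzero element of $\Q Q$ is nonzero in $E$, by induction on the size of its support. If the support has at least two elements, translate it to contain $1$. It then lies in $C$ but not in $C'$ for some convex jump. Group the terms by cosets of $C'$, and apply induction and independence.
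\end{proof}

In a model of $T$, call a marked complex $Y$ \emph{admissible} if:
\begin{itemize}
\item[\textbf{(i)}] the map $\partial:C_2(Y;E)\to C_1(Y;E)$ is injective;
\item[\textbf{(ii)}] each $2$-cell of $Y[j+1]$ not in $Y[j]$ has nonzero coefficient in some $c\in C_2(Y;E)$ with $\partial c\in C_1(Y[j];E)$;
\item[\textbf{(iii)}] the image of $\pi_1(Y)$ in $Q$ is nontrivial.
\end{itemize}
A tower is \emph{admissible} if all quotients of all its terms are admissible. For a given finite tower, this is a first-order sentence which we can write down.

\begin{step}\label{finite}
In no model of $T$ is there an infinite admissible tower.
\end{step}

\begin{proof}
Suppose that $(Y_i)$ is one. We first replace it by a sequence of quotients $U_i$ of $Y_i$ adapted to the order. Put $U_0=Y_0$. Given $U_i$, let $H_i\leq Q$ be the image of $\pi_1(U_i)$. By (iii), there is a nonzero nondecreasing homomorphism $\varphi_i:H_i\to\R$. The map $Y_{i+1}\to U_i$ is zero on rational first homology, so it lifts to the cover of $U_i$ defined by the kernel of $\varphi_i$. Let $U_{i+1}$ be the image of this lift, with the induced marking. Then $U_{i+1}$ is admissible and $H_{i+1}\leq\ker\varphi_i$. Hence $U_{i+1}\to U_i$ is a quotient map, but never an isomorphism.

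We show by induction on $j$ that the number of cells of $U_i[j]$ is bounded independently of $i$. For $j=k$ this is the desired contradiction. For $j=0$ it is clear. Suppose that it holds for $j$. After discarding finitely many indices $i$, the quotient maps identify all the $U_i[j]$ with a single complex $U$. Consider
$$K_i=\partial C_2(U_i;E)\cap C_1(U;E).$$
Pushing chains forward gives $K_{i+1}\subseteq K_i$. These are finite-dimensional $E$-spaces, so we may assume that they all equal one space $K$.

For each edge $e$ of $U$, fix the label $g_e\in Q$ of a path in $U$ from the basepoint to the start of $e$. Choose labels $g_e$ and $g_\sigma$ similarly for the other edges and the $2$-cells of each $U_i$, using paths in $U_i$ to their starts and sources. In the bases $\{g_\sigma\sigma\}$ and $\{g_ee\}$, the matrix of $\partial$ on $U_i$ has entries in $\Z H_i$. So $K$ is defined over every $E_{H_i}$, and the coordinates of its reduced echelon basis lie in every $E_{H_i}$.

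Let $z$ be a vector of this basis. By (i), there is a unique chain $c^i=\sum_\sigma c_\sigma\sigma\in C_2(U_i;E)$ with $\partial c^i=z$. It solves a linear system defined over $E_{H_i}$, so $c_\sigma\in E_{H_i}g_\sigma$. By (i) and (ii), each $2$-cell of $U_i[j+1]$ outside $U$ occurs in $c^i$ for one of the finitely many choices of $z$. Thus it suffices to fix $z$ and bound the number of cells occurring in $c^i$.

For $d\in E_Q$, let $\supp d\subseteq Q$ be the support of the series $1\cdot d$ given by Step~\ref{models} and Fact~\ref{grater}. It is well-ordered, and it is nonempty if $d\neq0$. For $H\leq Q$, the projection onto the series supported in $H$ commutes with the action of $H$, hence with that of $E_H$. Therefore $\supp d\subseteq Hg$ for $d\in E_Hg$.

Let $\sigma$ be a $2$-cell of $U_i$. Its \emph{children} are the cells $\tau$ of $U_{i+1}$ over $\sigma$ with $c_\tau\neq0$. By uniqueness, $c^{i+1}$ maps to $c^i$, so $c_\sigma=\sum_\tau c_\tau$. For a child $\tau$ we have $g_\tau\in H_ig_\sigma$. Put $\lambda(\tau)=\varphi_i(g_\tau g_\sigma^{-1})$. Distinct children are distinct lifts of $\sigma$ to the cover defined by $\varphi_i$, so they have distinct values of $\lambda$. Moreover,
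$$\supp c_\tau\subseteq\{hg_\sigma\mid h\in H_i,\ \varphi_i(h)=\lambda(\tau)\}.$$
It follows that $\supp c_\sigma$ is the disjoint union of the sets $\supp c_\tau$. In particular, $\sigma$ has a child exactly when $c_\sigma\neq0$. Since $\varphi_i$ is nondecreasing and the order is right-invariant, $\lambda(\tau)<\lambda(\tau')$ implies that all of $\supp c_\tau$ lies below all of $\supp c_{\tau'}$.

Suppose that the number of cells occurring in $c^i$ is unbounded. Then some cell has unboundedly many descendants per generation, and every such cell has a child with the same property. Following such children, we get a line of descent $(\sigma_i)$ in which $\sigma_i$ has a child $\tau_{i+1}\neq\sigma_{i+1}$ for infinitely many $i$. We may assume that $\lambda(\tau_{i+1})>\lambda(\sigma_{i+1})$ infinitely often. Indeed, otherwise we repeat the last two paragraphs with the reverse order and the homomorphisms $-\varphi_i$, as Fact~\ref{grater} allows. For each such $i$ pick $x_i\in\supp c_{\tau_{i+1}}$. Then $x_i$ exceeds every element of $\supp c_{\sigma_{i+1}}$, and this set contains all the later $x_{i'}$. So the $x_i$ form an infinite decreasing sequence in the support of the coefficient of the first cell of the line. That support is well-ordered, a contradiction.
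\end{proof}

\begin{step}
One can decide from the presentation and the word $w$ whether $w=1$ in $G$.
\end{step}

\begin{proof}
Let $\theta_r$ be the sentence saying that one of the finitely many towers of height $r$ is admissible. Clearly $\theta_{r+1}$ implies $\theta_r$. By Step~\ref{finite} and K\"onig's lemma, no model of $T$ satisfies all the $\theta_r$. By the compactness and completeness theorems of first-order logic, $T$ proves $\neg\theta_r$ for some $r$. The algorithm enumerates proofs until it finds such an $r$. It then computes the largest number $N$ of vertices of a term in a tower of height $r$.

Suppose that $w=1$, and take $\Delta$ from Step~\ref{fill}. Starting with its image in $X$ and applying Step~\ref{floor} repeatedly, we get a tower of height $r$ consisting of images of $\Delta$. By Step~\ref{models}, this tower is not admissible in the model $\D$. So some image $Y$ of $\Delta$ is not admissible there. It satisfies (i) by Step~\ref{inj}. It satisfies (ii) because the chains of Step~\ref{fill}(b) map to $C_2(Y;\Z G)$ without cancellation, as in the proof of Step~\ref{floor} with $t=1$. Hence (iii) fails, and $Y$ lifts to $\wX$. The image of $\Delta$ in $\wX$ therefore has at most $N$ vertices. By Step~\ref{fill}(c), we can compute a bound $N'$ for the number of cells of $\Delta$.

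The algorithm finally checks whether there is a connected complex with at most $N'$ cells, mapping to $X$, which has trivial first homology and contains a closed path spelling $w$. We have just seen that there is one if $w=1$. Conversely, the fundamental group of such a complex has finitely generated perfect image in $G$. This image is trivial by Fact~\ref{basic}, so $w=1$. This completes the proof of Theorem~\ref{main}.
\end{proof}

\begin{remark}
It follows that the Dehn function of a cycle-free group presentation can be computed from the presentation, although the proof gives no explicit bound. The injectivity in Step~\ref{inj} cannot be weakened to injectivity over $\Z G$, since there are finite aspherical presentations with unsolvable word problem \cite{CM}.

The paper \cite{S} also claimed a solution of the divisibility problem for cycle-free semigroups, which asks whether $u=vx$ for some positive word $x$. We do not settle it, because our argument needs the whole boundary loop to be given. Nor do we treat presentations in which only one of the two graphs is a forest. That case would include the word problem for all one-relation monoids, see \cite{N}.
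\end{remark}

\begin{thebibliography}{DNR}
\bibitem[A]{A} S.~I. Adian, \emph{Defining relations and algorithmic problems for groups and semigroups}, Trudy Mat. Inst. Steklov. \textbf{85} (1966).
\bibitem[C]{C} P.~M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge Univ. Press, 2006.
\bibitem[CM]{CM} D.~J. Collins and C.~F. Miller III, \emph{The word problem in groups of cohomological dimension 2}, in: Groups St Andrews 1997 in Bath, I, Cambridge Univ. Press, 1999.
\bibitem[DNR]{DNR} B.~Deroin, A.~Navas and C.~Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805.
\bibitem[DS]{DS} W.~Dicks and Z.~\v{S}uni\'c, \emph{Orders on trees and free products of left-ordered groups}, Canad. Math. Bull. \textbf{63} (2020).
\bibitem[G]{G} J.~Gr\"ater, \emph{Free division rings of fractions of crossed products of groups with Conradian left-orders}, Forum Math. \textbf{32} (2020).
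\bibitem[HP]{HP} R.~G. Hanlon and E.~Mart\'inez-Pedroza, \emph{Lifting group actions, equivariant towers and subgroups of non-positively curved groups}, Algebr. Geom. Topol. \textbf{14} (2014).
\bibitem[H]{H} J.~Howie, \emph{On pairs of 2-complexes and systems of equations over groups}, J. Reine Angew. Math. \textbf{324} (1981).
\bibitem[I]{I} M.~Inam, \emph{The word problem for some classes of Adian inverse semigroups}, Groups Complex. Cryptol. \textbf{9} (2017).
\bibitem[JL]{JL} A.~Jaikin-Zapirain and D.~L\'opez-\'Alvarez, \emph{The strong Atiyah and L\"uck approximation conjectures for one-relator groups}, Math. Ann. \textbf{376} (2020).
\bibitem[L]{L} P.~A. Linnell, \emph{Zero divisors and $L^2(G)$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{315} (1992).
\bibitem[M]{M} W.~Magnus, \emph{Das Identit\"atsproblem f\"ur Gruppen mit einer definierenden Relation}, Math. Ann. \textbf{106} (1932).
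\bibitem[N]{N} C.-F. Nyberg-Brodda, \emph{The word problem for one-relation monoids: a survey}, Semigroup Forum \textbf{103} (2021).
\bibitem[R]{R} J.~H. Remmers, \emph{On the geometry of semigroup presentations}, Adv. Math. \textbf{36} (1980).
\bibitem[S]{S} O.~A. Sarkisian, \emph{On the word and divisibility problems in semigroups and groups without cycles}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981).
\bibitem[W1]{W1} D.~T. Wise, \emph{Sectional curvature, compact cores, and local quasiconvexity}, Geom. Funct. Anal. \textbf{14} (2004).
\bibitem[W2]{W2} D.~T. Wise, \emph{Coherence, local indicability and nonpositive immersions}, J. Inst. Math. Jussieu \textbf{21} (2022).
\bibitem[Z]{Z} G.~Zadnik, \emph{Finitely presented subgroups of systolic groups are systolic}, arXiv:1307.3839.
\end{thebibliography}

\end{document}
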